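# Two covering moves for 4-manifolds

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that two local moves, the creation of a pair of nodes and the creation of a pair of cusps, relate any two simple coverings of $S^4$ of the same degree $d\ge5$ that are branched over embedded or nodal surfaces and have diffeomorphic connected total spaces. No stabilization is needed. The same holds for coverings of $B^4$ relative to the boundary, and also with free boundary if the Montesinos moves are allowed there. This extends the equivalence theorem of Bobtcheva and Piergallini from 2-handlebodies up to 2-equivalence to compact oriented 4-manifolds up to diffeomorphism. The bound on the degree is sharp: in degree 4 no system of local moves is sufficient.

## Introduction

Every closed connected oriented smooth 4-manifold is a simple 4-fold covering of $S^4$ branched over a surface with nodes [Pi95]. A fifth sheet allows the surface to be embedded [IP02], and there are similar results for manifolds with boundary [PZ19]. We ask how two such presentations of one manifold are related.

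In dimension 3 the answer is given by the Montesinos moves [Mo85]. The move $M_1$ changes two strands whose labels share one index by three half twists. The move $M_2$ changes a crossing between strands with disjoint labels. After the work of Piergallini [Pi95] and Apostolakis [Ap03] in low degree, Bobtcheva and Piergallini [BP04, BP12] proved that these moves suffice in every degree $d\ge4$. See [Mu25] for another approach.

They deduced this from a 4-dimensional theorem: in degree $d\ge4$, two ribbon moves and 1-isotopy classify connected coverings of $B^4$ branched over ribbon surfaces, up to 2-equivalence of the covering 2-handlebodies. This relation does not allow 3-handles and is conjectured to be finer than diffeomorphism. The final section of [BP04] raises the problem of passing to diffeomorphism, and that of finding moves for coverings of $S^4$.

We work with a larger class of branch sets. A *labelled surface* of degree $d$ is a compact proper surface $F$ in $B^4$ or $S^4$, together with a monodromy in $\Sigma_d$ that sends meridians to transpositions. It need not be orientable or ribbon. It is smooth except at finitely many interior points, of two kinds:

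- *nodes* $v^2=u^2$, where the two labels are disjoint;
- *cusps* $v^2=u^3$, where the labels generate a copy of $\Sigma_3$.

Here $(u,v)$ is a smooth chart with values in $\mathbb C^2$. A cusp is positive or negative according to the orientation of this chart, and $c(F)$ is the signed number of cusps.

For $u=u_1+iu_2$ put $\alpha_t(u)=u_1^2-t+iu_2$. Our moves consist in crossing $t=0$, in either direction, in the local families
$$N:\quad v^2=\alpha_t(u)^2,\qquad\qquad C:\quad v^2=\alpha_t(u)^3 .$$
For $t<0$ each family consists of two disjoint disks. Their labels are disjoint for $N$ and share exactly one index for $C$. The move $N$ is a finger move creating two nodes, and $C$ creates two cusps of opposite signs. If $u_1$ is read as time, they insert $M_2$ or $M_1$ followed by its inverse.

**Theorem 1.** *Let $F,F'\subset B^4$ be labelled surfaces of degree $d\ge5$ which coincide near $S^3$ and represent connected coverings. They are related by labelled isotopy relative to $S^3$ and moves $N$ and $C$ if and only if $c(F)=c(F')$ and the covering manifolds are diffeomorphic relative to the boundary.*

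For embedded or nodal surfaces the condition on $c$ is empty. It also disappears when the boundary may change. A *Montesinos move at the boundary* adds to $F$ the trace of $M_1^{\pm1}$ or $M_2$ in a collar $S^3\times[0,1]$. This trace has one cusp or one node.

**Theorem 2.** *Consider two labelled surfaces in $B^4$ whose coverings have connected boundary, for instance two ribbon surfaces with connected coverings. Stabilize them to any common degree $d\ge5$. They represent diffeomorphic oriented 4-manifolds if and only if they are related by labelled isotopy, moves $N$ and $C$, and Montesinos moves at the boundary.*

For closed manifolds only the two interior moves remain.

**Theorem 3.** *Let $F,F'\subset S^4$ be labelled surfaces of degree $d\ge5$ with connected coverings and with $c(F)=c(F')$. They represent diffeomorphic oriented 4-manifolds if and only if they are related by labelled isotopy and moves $N$ and $C$.*

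These statements use one more sheet than [BP04], and this cannot be avoided. Call *ball move* any change of a branched covering over a ball whose preimage is a disjoint union of balls, both before and after the change. Arbitrary singularities of the branch set are allowed. The moves $N$ and $C$ are ball moves.

**Theorem 4.** *The manifold $\#^5(S^1\times S^3)$ has two simple 4-fold coverings of $S^4$, each branched over a union of eight spheres with at most nodes, which are not related by isotopy and ball moves. Theorems 1, 2 and 3 all fail for $d=4$.*

Theorem 1 is proved in two steps. In Section 2 we allow extra sheets. We match the two ramification surfaces by tubes, as in [BS16], and apply the wrinkling theorem of Eliashberg and Mishachev. Wrinkles are removed by Alexander's device [Al20] of replacing a negatively mapped ball by the complement of its image. In Section 3 we remove the extra sheets from a one-parameter family. The count of sheets there is akin to the one for colourings of triangulations in [Wi09].

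The obstruction in Theorem 4 is a secondary form of the degree bound of Berstein and Edmonds [BE78], in the spirit of the 3-fold examples of [Mo85]. The results of [BP04, BP12] are used only for Theorem 2.

## 1. Preliminaries

### Labelled surfaces

Put $B=B^4$. A labelled surface $F$ determines a covering $p:W(F)\to B$. Near each point of $W(F)$ it has one of the forms
$$(u,z)\mapsto(u,z),\qquad (u,z)\mapsto(u,z^2),\qquad (u,z)\mapsto(u,z^3-3uz).$$
The points where $p$ is not locally injective form a smooth surface $R$, the *ramification surface*. Its points of local degree 3 are also called cusps.

We choose the smooth structure of $W(F)$ so that the cusp charts are smooth and, along the rest of $R$, the map $p$ is fibrewise squaring between tubular neighbourhoods. We write $F\simeq F'$ for the equivalence generated by $N$, $C$ and labelled isotopy relative to the boundary.

The creating direction of either move can be performed along any arc joining two smooth points of $F$ with suitable labels. One only has to extend the two tangent planes to a field of $u$-planes along the arc. Upstairs, $C$ is the family
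$$(u,z)\mapsto(u,z^3-3\alpha_t(u)z).\tag{1}$$
In particular both moves preserve the covering manifold.

A *deformation* is a level-preserving branched covering $P:\mathcal W\to B\times[0,1]$, constant near $\partial B$, which near each point of $\mathcal W$ is either a constant family of one of the three models or the family (1), with either direction of time. Charts are required to be smooth in the base. Different branches of the branch set need not be transversal.

**Lemma 1.1.** *Labelled surfaces joined by a deformation are equivalent.*

*Proof.* Let $U\subset B\times[0,1]$ be a small ball. On one component of $P^{-1}(U)$ we may compose $P$ with a level-preserving diffeomorphism supported in $U$. This keeps the local models and moves one branch independently of the others.

The branches have dimension 3 and the cusp curves have dimension 1. By transversality we can therefore arrange that there are no triple points, that cusp curves miss the other branches, and that branches meet transversally in curves on which time is a Morse function. Its critical points are finger or Whitney moves between branches with disjoint labels, that is, moves $N$. Away from these times and those of the moves $C$, the family is an isotopy. ∎

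Branch sets that are not transversal will tacitly be perturbed in this way.

### Slits

Let $\Delta$ be a 3-disk in the interior of the base, with two disjoint lifts missing $R$. To *slit* along them is to cut along both lifts and reglue crosswise. This adds the sphere $\partial\Delta$ to the branch set. Upstairs it removes two balls and identifies their boundaries to a 3-sphere, the *neck*.

Shrinking $\Delta$ is a deformation, which ends with a small unknotted sphere separate from $F$. We call the addition of such a sphere a *birth* and its removal a *death*.

Slits allow us to join sections. Suppose that regions $A$ and $X$ of the base meet along a 3-disk in their boundaries, and that they carry disjoint unramified sections. Extend both sections slightly, enlarge the disk by a thin collar leaving $A\cup X$, and slit along its two lifts. In the new covering the two sections fit together to an unramified section over $A\cup X$.

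Suppose $W(F)$ is connected. We define $\sigma F$ by adding a trivial sheet $B$ and joining it to $W(F)$ by a small slit. Unlike the usual stabilization over $B^4$, this punctures $W(F)$. The slit can be moved to any position and carried along a deformation, so $\sigma$ is well defined on equivalence classes.

### Tubes

In this paragraph $d\ge4$ and $W=W(F)$ is connected, so the monodromy is onto $\Sigma_d$. Fix an interior base point and number its preimages $1,\dots,d$.

Consider homotopy classes of paths $a$ in the complement of $F$ that run from the base point to a smooth point of $F$, the endpoint being free to slide. The group $\Gamma=\pi_1(B-F)$ acts on these classes. Each $a$ has two meridians $m_a^{\pm1}$ and a label $(i\,j)$. Its lifts from $i$ and $j$ join to form a path $\tilde a$ in $W$ between $i$ and $j$.

Let $\approx$ be the $\Gamma$-invariant equivalence relation generated by
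$$
\begin{aligned}
m_b^{\pm1}a&\approx a &&\text{if the labels of $a,b$ are disjoint,}\\
m_b^{\pm1}a&\approx m_a^{\pm1}b &&\text{if they share exactly one index,}
\end{aligned}\tag{2}
$$
with all choices of signs.

These relations become equalities after moves along parallel copies of the arc $a^{-1}b$. A move $N$ gives the first, by sliding the end of $a$ around a node. A move $C$ gives the trefoil relations $m_ba=m_a^{-1}b$ and $m_b^{-1}a=m_ab$, with the meridians oriented by the $v$-plane. A second move $C$, with the opposite matching of orientations at the ends of the arc, gives the other signs. By general position, a homotopy of paths survives further creating moves. Hence *any finite number of relations $a\approx a'$ become equalities after finitely many creating moves.*

Let $Q_{ij}=Q_{ji}$ be the set of $\approx$-classes with label $(i\,j)$. The next lemma is a variant of the Zara–Doro characterization of wreath products [Ha06] and of the description of 4-fold symmetric quandles in [HN12].

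**Lemma 1.2.** *The map $a\mapsto\tilde a$ is a bijection from $Q_{ij}$ to the set of homotopy classes of paths in $W$ from $i$ to $j$.*

*Proof.* Distinct letters denote distinct indices. For $a\in Q_{ij}$ and $b\in Q_{jk}$ let $a\circ b\in Q_{ik}$ be the class of $m_ba\approx m_ab$. The two expressions show that it depends only on the classes of $a$ and $b$. Its lift is $\tilde a\tilde b$. The relations (2) preserve lifts, so the map in the statement is well defined. We have
$$a\circ b=b\circ a,\qquad (a\circ b)\circ b=a,\qquad (a\circ b)\circ x=a\circ(b\circ x)\quad(x\in Q_{kl}).\tag{3}$$
The last identity holds because $m_x$ preserves $\circ$ and fixes the class of $a$.

*Surjectivity.* Meridians generate $\Gamma$, so every path from $i$ to $j$ is homotopic to a product of paths $\tilde a$. Two consecutive factors that visit three distinct indices can be merged. If there are no such factors, the product alternates between $i$ and $j$. If its length exceeds one, write its second factor as $x\circ y$ through a third index. The first three factors then merge into one. Induction on the length concludes.

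*Injectivity.* Choose $e_{1k}\in Q_{1k}$ and put $e_{kl}=e_{k1}\circ e_{1l}$. By (3), $e_{kl}\circ e_{lm}=e_{km}$. For fixed $i$, the bijections $x\mapsto e_{lk}\circ x$ therefore identify all the sets $Q_{ki}$ with a single set $X_i$.

For $a\in Q_{ij}$ define an involution $T_a$ of $\bigsqcup_i X_i$. It exchanges $X_i$ and $X_j$ by $x\mapsto x\circ a$, computed with any $k\ne i,j$, and it fixes the other points. By (3), $T_a$ is independent of $k$ and determines $a$. Moreover
$$T_{m_b^{\pm1}a}=T_bT_aT_b.$$
For disjoint labels this is clear, and for labels sharing one index it follows from (3). For equal labels it follows from the latter case by writing $a=x\circ y$.

These are the Wirtinger relations, so $m_a^{\pm1}\mapsto T_a$ defines an action of $\Gamma$. Indeed, a generic spanning disk writes a loop as a product of meridians. A generic homotopy between two such disks misses the singular points of $F$, and changes the product only by these relations and by cancelling pairs.

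The action defines an ordinary covering of $p^{-1}(B-F)$ with fibre $X_i$ over $i$. Since $T_a^2=1$ and $T_a$ fixes the other $X_k$, this covering extends to an ordinary covering of $W$. Transport along $\tilde a$ is $T_a$. Hence the homotopy class of $\tilde a$ determines $a$. ∎

Let $\gamma$ be an arc meeting $F$ only at its ends, with equal labels there when they are compared along $\gamma$. Adding a tube to $F$ along $\gamma$, with any framing, gives a labelled surface. The preimage of $\gamma$ contains exactly one circle.

Let $\Lambda$ be a finite list of free homotopy classes of unoriented loops in $W$. By Lemma 1.2 there are disjoint arcs whose circles represent $\Lambda$. Let $F[\Lambda]$ be the *set* of equivalence classes of the surfaces obtained by adding tubes along these arcs, with all possible framings.

**Proposition 1.3.**

(a) *The set $F[\Lambda]$ does not depend on the arcs.*

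(b) *It is constant along a deformation, if $\Lambda$ is carried along.*

(c) *Let $F^+$ be obtained from $F$ by a birth, and let the loops of $\Lambda$ avoid the new neck. If $\lambda$ crosses this neck exactly once, then $F^+[\Lambda,\lambda]=F[\Lambda]$.*

*Proof.* (a) Let $a^{-1}b$ and $a'^{-1}b'$ be arcs with freely homotopic circles. Replacing $(a,b)$ by $(ga,gb)$, with $g\in\Gamma$, changes the arc only by a homotopy. Taking for $g$ the projection of a suitable path in $W$, we may assume that $\tilde a\tilde b^{-1}$ and $\tilde a'\tilde b'^{-1}$ are homotopic loops based at the same point $i$.

Meridians whose labels do not involve $i$ preserve this condition. Applying one if necessary, we may assume that $a$ and $a'$ have different labels. Applying next $m_{a\circ a'}$, we get $a\approx a'$. Lemma 1.2 then gives $b\approx b'$.

So after creating moves, performed away from the arcs, the two systems of arcs are homotopic. In dimension 4 they are then isotopic. The moves commute with the addition of the tubes, which proves (a).

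(b) For each move, choose the arcs on its side $t<0$ and away from the ball where it takes place, and apply (a).

(c) Put the base point on the boundary of a small ball containing the new sphere $O$. By Lemma 1.2 for $F$, the class $\lambda$ is represented by an arc consisting of a standard path to $O$ inside the ball and a path to $F$ outside it. Choose the other arcs away from the ball and from this arc. With any framing, $O$ and its tube form a finger of $F$, which can be retracted. ∎

### Wrinkles

We use the following case of the theorem of Eliashberg and Mishachev [EM97], restated in [EM09, 4.4.2].

**Wrinkling theorem.** *Let $f_t:V\to V'$, $t\in[0,1]$, be a family of maps between 4-manifolds, covered by fibrewise isomorphisms $\Phi_t:TV\to TV'$. Suppose that $\Phi_t=df_t$ near a closed set $K\supset V\times\{0,1\}$ with relatively compact complement. Then there is a family $g_t$, equal to $f_t$ near $K$, which consists of local diffeomorphisms outside finitely many disjoint open subsets of $V\times[0,1]$. On each of these it is equivalent, as a family, to*
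$$(y,x)\mapsto\bigl(y,\;x^3+3(|y|^2+s^2-1)x\bigr),\qquad y\in\mathbb R^3,\ x\in\mathbb R,$$
*near the ball $|y|^2+x^2+s^2\le1$, where $s$ is the parameter.*

## 2. From diffeomorphisms to stable equivalences

This section proves Theorem 1 up to the addition of sheets.

**Proposition 2.1.** *Let $F,F'$ have degree $d\ge3$, coincide near $\partial B$, and satisfy $c(F)=c(F')$. If their coverings are connected and diffeomorphic relative to the boundary, then $\sigma^nF\simeq\sigma^nF'$ for some $n$.*

We regard the coverings as maps $p,p':W\to B$ that agree near $\partial W$, with ramification surfaces $R,R'$. All isotopies, homotopies and isomorphisms of spin structures are relative to $\partial W$. Composing $p$ with a diffeomorphism of $W$ does not change $F$.

Identify a neighbourhood of $R$ with its normal bundle $\nu$, and let $\nu\to\nu^2$ be fibrewise squaring. Here $\nu^2=\nu/\pm1$, which needs no orientation. Let $T_R$ be the bundle on $W$ which is $TW$ away from $R$ and is the pull-back of the tangent bundle of $\nu^2$ near $R$. The two pieces are glued by the differential of the squaring map. The choices involved form a contractible space.

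**Lemma 2.2.** *Outside small balls around the cusps, $dp$ induces an isomorphism $T_R\cong p^*TB$. The obstruction to extending it over a positive cusp generates $\pi_3$ of one factor of $\mathrm{Spin}(4)=S^3\times S^3$. At a negative cusp it generates $\pi_3$ of the other factor.*

*Consequently, without any assumption on $c$, the normal Euler number $e$ of $R\cup R'$ in the double $W\cup-W$ satisfies*
$$3e=\pm2\bigl(c(F)-c(F')\bigr).\tag{4}$$

*Proof.* The first assertion follows from the definition of $T_R$. At a positive cusp use the coordinates $z$ and $h=u-z^2$. Then $R=\{h=0\}$ and $p=(h+z^2,\,-2z^3-3hz)$.

On the sphere $|z|^2+|h|^2=1$, the field $\xi=\partial_h-\frac12\bar z\,\partial_z$ spans the kernel of $dp$ along $R$. The frame $(\partial_z,\xi)$ extends over the ball, with $\partial_z$ tangent to $R$. Thus $(\partial_z,\xi/h)$ represents the trivialization of $T_R$ that extends over the ball. Apply $dp$ to it, and add $3z$ times the first row to the second. The resulting matrix is
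$$\begin{pmatrix}2z&\bar h\\-3h&\frac32\bar z\end{pmatrix},$$
which represents a generator of $\pi_3(SU(2))$. Reversing the orientation exchanges the two factors of $\mathrm{Spin}(4)$.

The maps $p$ and $p'$ make the double a covering of $S^4$. Its tangent bundle and the pull-back of $TS^4$ both have $p_1=0$. For a plane bundle, $p_1$ is the square of the Euler class, so replacing $\nu$ by $\nu^2$ changes $p_1$ by $(4-1)e$. Each cusp contributes a further $\pm2$, with opposite signs for opposite cusps. This gives (4). ∎

The spin structure of $B$ pulls back to a spin structure $\mathfrak s$ on $W-R$ which extends across no component of $R$. We call such an $(R,\mathfrak s)$ a *characteristic pair*.

**Lemma 2.3.** *After moves $C$ on $F$ and $F'$ and an isotopy of $W$, we have $(R,\mathfrak s)=(R',\mathfrak s')$. We may also assume that $R$ is connected, that $H_1(R)\to H_1(W)$ is onto, and that both coverings have at least two cusps of each sign.*

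*Proof.* We first find a cobordism. By the Pontryagin–Thom construction, a characteristic pair gives a lift of $w_2:W\to K(\mathbb Z/2,2)$ through the Thom class $MO(2)\to K(\mathbb Z/2,2)$. Conversely, a transversal lift gives a characteristic pair.

The space $MO(2)$ is simply connected, with $\pi_2=\mathbb Z/2$, $\pi_3=0$ and $\pi_4\cong\mathbb Z$. The last group is the cobordism group of closed surfaces in $\mathbb R^4$, and the normal Euler number is injective on it [Th54, CKSS02].

The only obstruction to a homotopy between our two lifts thus lies in
$$H^5\bigl(W\times[0,1],\partial(W\times[0,1]);\pi_4\bigr)\cong\mathbb Z.$$
It is cancelled by adding to $R'$ a suitable closed surface in a small ball. Normal Euler numbers are cobordism invariants, and $e=0$ by (4). So the added surface has Euler number zero, and the obstruction was zero already. Hence $R$ and $R'$ are cobordant in $W\times[0,1]$, with a spin structure on the complement extending $\mathfrak s$ and $\mathfrak s'$.

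Say that two characteristic pairs are *tube equivalent* if they become isotopic after tubes are added to both. A tube is added inside a ball, and the spin structure outside the ball extends uniquely over the complement of the new surface. Two systems of tubes on one surface can be made disjoint, so this is an equivalence relation.

Make time a Morse function on the cobordism. A critical point of index 1 or 2 adds or removes a tube. One of index 0 or 3 adds or removes a small unknotted sphere, which is absorbed by tubing it to the rest of the surface. Hence our two pairs are tube equivalent. Further tubes on both give the stated properties of $R$.

It remains to realize a tube on $R$ by a move $C$. Let $\gamma$ be its core. Generically $p(\gamma)$ is an embedded arc meeting $F$ only at its ends. The labels there are $(i\,j)$ and $(i\,k)$, where $i$ is the sheet containing $\gamma$. If $j=k$, insert into $p(\gamma)$ a meridian labelled $(k\,l)$ with $l\ne i$. Its lift in sheet $i$ is null-homotopic in $W-R$, so $\gamma$ changes only by an isotopy. We may therefore assume $j\neq k$ and perform $C$ along $p(\gamma)$.

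In (1) the ramification surface is $z^2=\alpha_t(u)$. On its trace, $t=u_1^2-\operatorname{Re}z^2$ has one critical point, of index 1, whose descending arc is $\gamma$. So the move adds a tube along $\gamma$. Up to isotopy there are two such tubes, distinguished by how they match local orientations at the ends [Bo88]. Both are obtained, by the two ways of matching orientations with the $u$-plane field. The spin structure is unchanged outside a ball around $\gamma$. Finally, each move adds one cusp of each sign. ∎

We say that $p$ and $p'$ have the *same shape* if $R=R'$ and, near each point of $R$, we have $p'=\psi\circ p$ for a local diffeomorphism $\psi$ of $B$. In that case $dp'\circ dp^{-1}$ extends across $R$ as $d\psi$, and defines a map
$$\delta(p,p'):(W,\partial W)\to(GL_4^+(\mathbb R),1).$$

**Lemma 2.4.** *In the situation of Lemma 2.3, after composition with diffeomorphisms of $W$, the maps $p$ and $p'$ have the same shape and $\delta(p,p')$ is null-homotopic.*

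*Proof.* The Riemann–Hurwitz formula reads $\chi(W)=d-\chi(R)-\#\{\text{cusps}\}$. Since $c(F)=c(F')$, the two maps have equally many cusps of each sign.

An isotopy of the pair $(W,R)$ matches the cusps. A further one matches their charts, because complex conjugation is a symmetry of the cusp model that preserves the orientation of $W$ and reverses that of $R$. Uniqueness of tubular neighbourhoods, along the rest of $R$, now gives the two maps the same shape.

Since $\mathfrak s=\mathfrak s'$, the map $\delta(p,p')$ lifts, up to homotopy, to
$$(\delta_+,\delta_-):(W,\partial W)\to(S^3\times S^3,1).$$
The factors are named after the signs of the cusps in Lemma 2.2.

Let $\mathcal D$ be the group of diffeomorphisms $\varphi$ such that $p\varphi$ has the same shape as $p$ and $\varphi$ is joined to the identity by an isotopy $\varphi_t$ preserving $R$. By the construction just given, every motion of the cusps in $R$ that ends with a sign-preserving permutation comes from such an isotopy. By the chain rule, $\varphi\mapsto\delta(p,p\varphi)$ defines a homomorphism
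$$\mathcal D\to[(W,\partial W),(S^3\times S^3,1)].$$
It suffices to show that this is onto, for then we can replace $p$ by a suitable $p\varphi$.

For each factor $S^3$, a homotopy class has a primary invariant in $H^3(W,\partial W)\cong H_1(W)$. A class with vanishing primary invariant is supported in a ball, where it is an element of $\pi_4(S^3)=\{0,\eta\}$.

Let $E$ be the bundle over $W\times S^1$ with clutching map $\delta(p,p\varphi)$. It is formed by the bundles $(p\varphi_t)^*TB$. By Lemma 2.2 it is obtained from the pull-back of $T_R$ by inserting the appropriate generator of $\pi_4(B\mathrm{Spin}(4))$ transversally along the track of each cusp.

Move one positive cusp around a loop $\gamma\subset R$. Compared with the constant motion, the second Chern classes of the two half-spin bundles of $E$ change by the duals of $\pm[\gamma]$ and $0$. These differences are the suspensions of the primary invariants of $\delta_+$ and $\delta_-$. A negative cusp acts in the same way on the other factor. Since $H_1(R)\to H_1(W)$ is onto, all pairs of primary invariants occur.

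Next take two cusps of the same sign. Choose a chart of $(W,R)$ in which their charts $(z,h)$ are translates of each other, and exchange them by translations along $R$. The exchange of two equally framed points of $\mathbb R^4$ represents the nonzero element of $\pi_1(\Omega^4S^4)=\pi_5(S^4)$, which is the suspension of $\eta$. The loop of bundles is its image under the map $S^4\to B\mathrm{Spin}(4)$ given by the inserted generator. So the clutching map is supported in a ball, and is $\eta$ in the corresponding factor and trivial in the other. This proves surjectivity. ∎

*Proof of Proposition 2.1.* Apply Lemmas 2.3 and 2.4. Let $j:V\to B$ be a thin regular neighbourhood of $F$, with the branches at each node separated, so that $j$ is an immersion. On a neighbourhood $U$ of $R$ we have $p=jq$, where $q:U\to V$ is a homotopy equivalence. As the shapes agree, $p'=j'q$ for another immersion $j'$.

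The null-homotopy of $\delta(p,p')$ gives a homotopy from $dj$ to $dj'$. The manifold $V$ is built on its part near $\partial B$ with handles of index at most 2. By the Smale–Hirsch theorem there is a regular homotopy $j_t$ from $j$ to $j'$ that realizes this homotopy of differentials, up to homotopy with fixed ends.

Extend $j_tq$ to a homotopy $f_t$ from $p$ to $p'$, fixed near $\partial W$ and sending interior to interior. The null-homotopy of $\delta$ provides isomorphisms $\Phi_t:T(W-R)\to f_t^*TB$ which agree with $df_t$ near $R$, near $\partial W$ and near $t=0,1$. The wrinkling theorem gives a family $g_t$ from $p$ to $p'$. It has the covering models along $R$, and elsewhere it is an orientation-preserving local diffeomorphism, except for $n$ disjoint wrinkles.

Consider one wrinkle at a parameter $|s|<1$. The ball $D_s=\{|y|^2+x^2\le1-s^2\}$ is mapped homeomorphically, with reversed orientation, onto a lens $L_s$. Remove its interior and glue in $B-\operatorname{Int}L_s$, mapped by inclusion.

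Along the two faces of the lens the new map is a local homeomorphism. Around the equator $\{x=0,\ |y|^2=1-s^2\}$, the exterior of $D_s$ covers the lens twice and its complement once. The new map is therefore a double covering branched along the image of the equator, which is a smooth sphere. As $|s|\to1$ this sphere shrinks to a point. For $|s|>1$ we include a separate trivial sheet $B$.

We obtain a family of degree $d+n$. It is a deformation, except at the times when a trivial sheet is attached or detached by a small slit. Before each attachment and after each detachment, keep the slit at a small size, and carry it along a path in $W$ that avoids $R$ and the wrinkles. The result is a deformation from $\sigma^nF$ to $\sigma^nF'$. ∎

## 3. From stable equivalences to equivalences

We now remove the extra sheets, one at a time.

**Proposition 3.1.** *Let $F,F'$ have degree $d\ge5$ and connected coverings. If $\sigma F\simeq\sigma F'$, then $F\simeq F'$.*

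We shall use slits to construct a trivial sheet throughout the family, and then delete it. The slits add summands $S^1\times S^3$, which Proposition 1.3 will cancel.

Call a subset of a manifold *of codimension at least $m$* if it lies in a countable union of submanifolds of codimension at least $m$. Upper bounds on dimension are understood in the same way.

**Lemma 3.2.** *Let $\pi:\Omega'\to\mathbb R^4$ be a local diffeomorphism and let $K\subset\mathbb R^4$ be compact. Suppose that, for every $j\ge0$, the points of $K$ with at most $j$ preimages form a set of dimension less than $j$. Then $K$ is covered by the interiors of finitely many smooth strictly convex disks which have pairwise disjoint lifts to $\Omega'$.*

*Proof.* Give $\Omega'$ a locally finite triangulation, linear with respect to $\pi$, whose closed vertex stars project injectively. Simplices containing different points of a fibre then have disjoint sets of vertices.

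Perturb the vertices generically. The images of $j$ three-dimensional simplices with disjoint vertex sets then have no common point on any of the countably many given submanifolds of dimension less than $j$. For $j=5$ we take this submanifold to be $\mathbb R^4$.

It follows that each point of $K$ has a preimage in the interior of a 4-simplex. Finitely many open 4-simplices therefore project onto a cover of $K$. Shrink them slightly to smooth strictly convex disks. ∎

Let $P:\mathcal W\to B\times[0,1]$ be a deformation from $\sigma F$ to $\sigma F'$, generic as in Lemma 1.1, and extend it constantly to all $t\in\mathbb R$. Choose polar coordinates on $B$, with radius $r\in[0,1]$, whose centre misses all the branch surfaces and the two disks used for $\sigma$. For some $r_1<1$ the family is constant over $\{r\ge r_1\}$, and the additional sheet is a section $\tau$ there.

Let $\Omega$ be the open set obtained from $\mathcal W$ by removing the ramification set and, at the times $t=0$ and $t=1$, the closure of the additional sheet. Put
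$$\ell(y)=d+1-\#\bigl(\Omega\cap P^{-1}(y)\bigr).$$
A smooth branch costs two sheets in codimension 2. A cusp costs three and a node costs four, both in codimension 4. The times $0$ and $1$ cost one more sheet in one more codimension. At these times the disks used for $\sigma$, which miss $F$ and $F'$, cost two sheets in codimension 2. Hence
$$\{\ell\ge m\}\ \text{has codimension at least } m\ \text{in } B\times\mathbb R.\tag{5}$$
Since $d+1\ge6$, the map $\Omega\to B\times\mathbb R$ is onto.

Put $Z=S^3\times[0,1]$, the second factor being time. Away from the centre, write points of $B\times[0,1]$ as $(q,r)$ with $q\in Z$. A *cell* is a smooth 4-disk in $S^3\times\mathbb R$ which is convex, with positively curved boundary, in some product chart. Its time slices are 3-disks, which shrink to points at two extreme times.

**Lemma 3.3.** *There are cells $D_1,\dots,D_n$ and smooth functions $0<f_0\le\dots\le f_n<1$ on $Z$ with the following properties.*

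(a) *The function $f_0$ is constant, $f_n>r_1$, and $f_k>f_{k-1}$ exactly on $Z\cap\operatorname{Int}D_k$.*

(b) *The sets $X_0=\{r\le f_0\}$ and*
$$X_k=\{(q,r):q\in D_k\cap Z,\ f_{k-1}(q)\le r\le f_k(q)\}$$
*have pairwise disjoint lifts $s_k$ to $\Omega$.*

(c) *These lifts are disjoint from $\tau(\{r\ge f_n\})$.*

*Proof.* Take $f_0$ small. For $s_0$ take a sheet over $X_0$ which is not the additional one at $t=0$ or at $t=1$. We then add *bumps* $f_k=f_{k-1}+\varepsilon_k\beta_k$, where $\beta_k\ge0$ is positive exactly on $\operatorname{Int}D_k$. These functions are defined on all of $S^3\times\mathbb R$. We call the graph of the current function $f$ the *front*.

*General position.* Let $b(q)$ be the number of cells chosen so far whose boundary contains $q$. We maintain the condition that, for all $m$, the sets
$$\{(q,r):\ell(q,r)+b(q)\ge m\}\quad\text{and}\quad\{q:\ell(q,f(q))+b(q)\ge m\}\tag{6}$$
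have codimension at least $m$. Initially this follows from (5) and the choice of the centre. A generic small translation of a new cell preserves both conditions when $b$ is updated. By Sard's theorem, a generic $\varepsilon_k$ then gives the second condition for the new front over $\operatorname{Int}D_k$. Elsewhere the front has not moved.

The set $X_k$ meets the front over $q$ only if $q\in D_k$ and $q$ is interior to no later cell. Here $D_0$ means all of $S^3\times\mathbb R$. So at most $b(q)+1$ of the lifts meet the fibre over $(q,f(q))$. The number of unused points of $\Omega$ in this fibre is at least
$$5-\ell(q,f(q))-b(q).$$
By (6), the points $q\in Z$ with at most $j$ unused points above them form a set of dimension less than $j$.

*Clearing a section.* Let $s$ be a section defined near the part of the front over a compact set $L\subset Z$, and let $D$ be a cell. We claim that arbitrarily thin bumps make $s$ disjoint from all the lifts on and above the front over $L\cap D$. The lifts of these thin bumps will avoid $s$ over all of $L$.

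Let $K$ be the compact set of $q\in L\cap D$ for which $s(q,f(q))$ lies in one of the lifts. Let $\Omega'$ be the part of $\Omega$ over the front, in a chart containing $D$, from which we remove the lifts and the image of $s$ over $L$. Removing $s$ costs nothing over $K$, so Lemma 3.2 applies.

Add thin generic bumps over the resulting cells, with the resulting lifts. These lifts are disjoint from each other, from the earlier ones, and from $s$. Over $K$ the front now lies strictly above all the earlier sets $X_k$. Over the rest of $L\cap D$ there was no conflict. This proves the claim.

*Advancing the front.* Cover $Z$ by the interiors of small cells $E_1,\dots,E_h$. Take a partition of unity $(\beta^i)$ on $Z$ with $\beta^i$ positive exactly on $\operatorname{Int}E_i$. By compactness, if the cells and $\varepsilon>0$ are small enough, $\Omega$ has a section near every set $E_i\times[r-2\varepsilon,r+2\varepsilon]$ that we encounter.

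Add the bumps $\varepsilon\beta^1,\dots,\varepsilon\beta^h$ cyclically. Before each one, choose such a section, clear it over a slightly larger cell, and use it as the lift of the bump. Perturb the bump to maintain (6). Each cycle raises the front by $\varepsilon$, and the total error due to thin bumps and perturbations can be kept below $\varepsilon$. After finitely many cycles the front lies in $\{r_1<r<1\}$.

Finally, clear $s=\tau$, with $L=Z$, over each $E_i$ in turn. This gives (c). ∎

*Proof of Proposition 3.1.* Thicken the lifts of Lemma 3.3 to pairwise disjoint sets $H_k\subset\Omega$, still disjoint from $\tau(\{r\ge f_n\})$. For $k\ge1$ we do so by slightly enlarging the cell and the intervals $[f_{k-1},f_k]$. The time slices of the $H_k$ are balls, except where they are points or empty.

*The family of degree $d$.* Start with the section $\rho_0=s_0$. Suppose that, after $k-1$ slits, we have an unramified section $\rho_{k-1}$ over $\{r\le f_{k-1}\}$, with values in the interior of the part of the covering that comes from $H_0\cup\dots\cup H_{k-1}$. It is disjoint from $H_k$, which no slit has touched.

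Join $\rho_{k-1}$ to $s_k$ by a slit in each time slice, as in Section 1. Explicitly, use the graph over a cell slightly larger than $D_k$ of a function equal to $f_{k-1}$ on $D_k$ and slightly greater outside it. The boundary of this graph lies above the graph of $f_k$. We thus obtain an unramified section $\rho_k$ over $\{r\le f_k\}$.

The $k$-th slit exists during an interval of time, where we call $k$ *active*. At an end of this interval inside $(0,1)$ there is a birth or a death. We may assume that these times are all distinct and differ from $0$ and $1$.

After the last slit, remove $\rho_n(\{r<f_n\})$ and $\tau(\{r>f_n\})$. Glue the two boundary spheres that remain over $\{r=f_n\}$. This gives a family $F_t$ of degree $d$ which agrees with $F$ near $\partial B$. It is a deformation except for finitely many births and deaths.

*Its topology.* Fix $t$. Each active slit forms the connected sum of the ball $H_k$ with the piece that contains the preceding section. So $H_0$ and the active balls become one punctured 4-sphere. Removing the ball $\rho_n(\{r<f_n\})$ gives a punctured 4-sphere $G_t$. Its boundary consists of $S_0=\partial H_0$, the spheres $S_k=\partial H_k$ for active $k$, and the gluing sphere $S_\infty$. The rest of $W(F_t)$ is the original covering manifold with some balls and a boundary collar removed, so it is connected.

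Call a list $\Lambda_t$ *good* if it consists of one loop $\lambda_k$ for each active $k\ge1$ and for $k=\infty$, where $\lambda_k$ crosses $S_0$ and $S_k$ once each and misses the other boundary spheres of $G_t$.

Choose a good list at $t=0$ and carry it along. Near the birth or death of the $k$-th slit, its neck is parallel to $S_k$. At a birth we add a loop $\lambda_k$, and at a death we discard it. By Proposition 1.3(b) and (c), the set $F_t[\Lambda_t]$ does not change. Hence
$$F_0[\Lambda_0]=F_1[\Lambda_1]$$
for two good lists $\Lambda_0$ and $\Lambda_1$.

*Its ends.* At $t=0$ all the $H_k$ avoid the closure of the additional sheet. So the slits are performed in $W(F)$. The final gluing replaces the ball $\rho_n(\{r\le f_n\})$ by the corresponding part of the additional sheet, which carries the slit of $\sigma$. This amounts to one more slit in $W(F)$, whose neck is parallel to $S_\infty$.

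Shrink and remove this last slit, and then the active slits in reverse order. At each step Proposition 1.3 removes the corresponding loop. Therefore $F_0[\Lambda_0]$ consists of the class of $F$ alone. In the same way $F_1[\Lambda_1]$ consists of the class of $F'$, and so $F\simeq F'$. ∎

## 4. The equivalence theorems

*Proof of Theorem 1.* The moves preserve $c$ and the covering manifold relative to its boundary. Conversely, Proposition 2.1 gives $\sigma^nF\simeq\sigma^nF'$, and $n$ applications of Proposition 3.1 give $F\simeq F'$. ∎

A sequence of labelled isotopies and Montesinos moves induces a diffeomorphism of the covering 3-manifolds. It is well defined up to isotopy, because each move changes the covering only inside balls. For Theorem 2 we need to prescribe this diffeomorphism.

We use two results of Bobtcheva and Piergallini, valid for $d\ge4$. The first is that labelled links of degree $d$ with diffeomorphic connected oriented coverings are related by such a sequence [BP04, Theorem 3]. The second is the equivalence between their quotient category of labelled ribbon surface tangles and the category of 3-dimensional cobordisms [BP12, Chapter 5]. Read on the boundaries of the ribbon surface tangles, it gives the following.

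> For every $g$ there is a labelled finite subset of $S^2$ whose covering is a connected surface $\Sigma$ of genus $g$. There is a class of labelled tangles in $B^3$ and in $S^2\times[0,1]$, ending on these sets and closed under stacking, with two properties. First, every compact connected oriented 3-manifold bounded by $\pm\Sigma$, and the mapping cylinder of every orientation-preserving diffeomorphism of $\Sigma$, is represented by a tangle of the class. Second, two tangles of the class in $B^3$ whose coverings are diffeomorphic relative to the boundary are related by labelled isotopy and Montesinos moves inside $B^3$.

**Lemma 4.1.** *For $d\ge4$, every orientation-preserving diffeomorphism between the connected coverings of two labelled links of degree $d$ is induced by labelled isotopy and Montesinos moves.*

*Proof.* Let $Y$ be the covering manifold. By the first result, it suffices to find one labelled link for $Y$ at which every mapping class is induced by a closed sequence of moves.

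The mapping class group of $Y$ is finitely generated, by [HM90] and geometrization. By the Reidemeister–Singer theorem, a sufficiently stabilized Heegaard splitting $Y=H\cup_\Sigma H'$ is preserved up to isotopy by every generator. Represent $H$ and $H'$ by tangles $T$ and $T'$ of the class.

Given a generator $\varphi$, let $A$ be a tangle for the mapping cylinder of $\varphi|_\Sigma$. This map extends over both handlebodies, so there are sequences of moves
$$T\cup T'\ \longrightarrow\ (T\cup A)\cup T'=T\cup(A\cup T')\ \longrightarrow\ T\cup T',$$
each supported in one of the two balls. The induced diffeomorphism preserves the splitting up to isotopy and acts on $\Sigma$ as $\varphi^{\pm1}$. A diffeomorphism of a handlebody is determined up to isotopy by its boundary values. So the induced class is $\varphi^{\pm1}$. ∎

*Proof of Theorem 2.* A Montesinos move at the boundary adds a product collar to the covering, so all the moves preserve its diffeomorphism type.

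Conversely, take an orientation-preserving diffeomorphism $W(F)\to W(F')$ and realize its boundary restriction by Lemma 4.1. After adding the corresponding traces to $F$, the two surfaces agree near $S^3$ and their coverings are diffeomorphic relative to the boundary. By (4), $c(F)-c(F')$ is divisible by 3.

The move $M_1^{-1}$ is, up to isotopy, a composition of two moves $M_1$ in the same ball [BP04, Introduction]. This gives a closed sequence of three moves, which can be performed on any two strands whose labels share one index. It induces the identity, being supported in balls upstairs. Its trace has three cusps, and their signed number is divisible by 3 by (4). So this number is $\pm3$, and the reversed sequence has the opposite sign.

Adding such traces we obtain $c(F)=c(F')$, and Theorem 1 applies. ∎

*Proof of Theorem 3.* The moves preserve the covering manifold. For the converse, choose a small ball disjoint from $F\cup F'$. By the disk theorem, an orientation-preserving diffeomorphism between the coverings can be isotoped to match the $d$ lifts of this ball. Apply Theorem 1 to the complementary ball. ∎

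*Proof of Theorem 4.* Give the torus $\mathbb T=\mathbb R^5/\mathbb Z^5$ its product cell structure, with skeleta $\mathbb T^{(k)}$. Thus $\mathbb T^{(1)}$ is a wedge of five circles. For a 4-fold branched covering $p:M\to S^4$ and a map $\varphi:M\to\mathbb T^{(1)}$, define
$$\operatorname{Tr}\varphi(y)=\sum_{x\in p^{-1}(y)}\deg_x(p)\,\varphi(x).$$
This is continuous, and at most four of its coordinates are nonzero at each point. So it is a map $S^4\to\mathbb T^{(4)}$, whose homotopy class depends only on that of $\varphi$. Call $p$ *traceless* if this map is null-homotopic for every $\varphi$.

Tracelessness is preserved by isotopy and by ball moves. Indeed, any $\varphi$ is homotopic to a map that vanishes on the preimage of the ball. Such a map is defined on both coverings and has the same trace for both.

Let $p_0$ be a connected 4-fold covering branched over eight separate small unknotted spheres. Its total space consists of four punctured 4-spheres joined by eight necks, so it is $\#^5(S^1\times S^3)$. Any $\varphi$ is homotopic to a map that vanishes outside small neighbourhoods of the necks. At most two points of a fibre then contribute, so the trace takes values in $\mathbb T^{(2)}$. The universal cover of $\mathbb T^{(3)}$ is 2-connected, so its 2-skeleton is contractible inside it. Hence $p_0$ is traceless.

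To construct $p_1$, identify $S^4$ with $\partial[-1,1]^5$ and start with the trivial covering with five sheets. Lift the two facets $X_i^\pm=\{y_i=\pm1\}$ to the $i$-th sheet. These ten lifts are disjoint. In the order
$$X_1^+,\dots,X_5^+,X_1^-,\dots,X_5^-,$$
each facet from the second to the ninth meets the union of the earlier ones in a 3-disk. After rounding corners, eight slits therefore give a section over the union of the first nine facets.

As in Section 3, remove this section and the lift of the tenth facet, and glue the two boundary spheres. We obtain a simple 4-fold covering $p_1$ branched over eight spheres, which we make transversal. Its total space consists of a 4-sphere with ten holes, to which five twice-punctured 4-spheres are attached. So it is again $\#^5(S^1\times S^3)$.

Let $\psi:[-1,1]\to[0,1]$ be monotone, equal to $0$ near $-1$ and to $1$ near $1$. On the $i$-th sheet let $\varphi$ be $\psi(y_i)$ in the $i$-th circle. This map vanishes near the ten lifts, where all the cutting and gluing takes place. It therefore defines a map on the total space of $p_1$, with
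$$\operatorname{Tr}\varphi(y)=\bigl(\psi(y_1),\dots,\psi(y_5)\bigr)\bmod\mathbb Z^5 .$$
The lift of this trace to the 4-skeleton of $\mathbb R^5$ has degree one onto the boundary of a unit cube, which is a nonzero 4-cycle. So $p_1$ is not traceless, and it is not related to $p_0$.

This disproves Theorem 3 for $d=4$, and hence also Theorem 1, which implies it. For Theorem 2, remove from each base a regular neighbourhood of three paths labelled $(1\,2)$, $(2\,3)$, $(3\,4)$. This is a ball whose preimage is a ball, so we get two coverings of $B^4$ by the same manifold, with boundary $S^3$. A sequence of moves between them as in Theorem 2 would give, after coning off the boundary, a sequence of isotopies and ball moves from $p_0$ to $p_1$. ∎

## 5. Final remarks

Neither move can be omitted from Theorem 3. The move $C$ preserves the number of nodes, which $N$ changes. The move $N$ preserves the topological type of the ramification surface, which the covering manifold does not determine. To see this, start with $d-1$ separate unknotted spheres representing $S^4$, perform a birth, and cancel it by a tube as in Proposition 1.3. The group $\Gamma$ is transitive on the $\approx$-classes, so the tube may be chosen with both ends on one sphere. The new branch surface is embedded and has a component that is not a sphere.

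For ribbon surfaces, Theorem 2 replaces 2-equivalence by diffeomorphism, but it passes through surfaces which have nodes and cusps and need not be ribbon. We do not know whether labelled isotopy and the ribbon moves of [BP04] suffice when the moves are applied only to ribbon surfaces. Our results do not decide whether diffeomorphic 2-handlebodies are 2-equivalent.

The bounded examples in Theorem 4 have nonzero third homology, so they are not 2-handlebodies. It remains open whether Theorem 2 holds in degree 4 when both surfaces are ribbon. Section 2 works for $d\ge3$ and Proposition 1.3 for $d\ge4$; the fifth sheet is needed only for Lemma 3.3.

## References

[Al20] J. W. Alexander, *Note on Riemann spaces*, Bull. Amer. Math. Soc. 26 (1920).

[Ap03] N. Apostolakis, *On 4-fold covering moves*, Algebr. Geom. Topol. 3 (2003), 117–145.

[BE78] I. Berstein and A. L. Edmonds, *The degree and branch set of a branched covering*, Invent. Math. 45 (1978).

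[Bo88] J. Boyle, *Classifying 1-handles attached to knotted surfaces*, Trans. Amer. Math. Soc. 306 (1988).

[BP04] I. Bobtcheva and R. Piergallini, *Covering moves and Kirby calculus*, arXiv:math/0407032.

[BP12] I. Bobtcheva and R. Piergallini, *On 4-dimensional 2-handlebodies and 3-manifolds*, J. Knot Theory Ramifications 21 (2012); arXiv:1108.2717.

[BS16] R. İ. Baykur and N. Sunukjian, *Knotted surfaces in 4-manifolds and stabilizations*, J. Topol. 9 (2016).

[CKSS02] J. S. Carter, S. Kamada, M. Saito and S. Satoh, *Bordism of unoriented surfaces in 4-space*, Michigan Math. J. 50 (2002).

[EM97] Y. Eliashberg and N. Mishachev, *Wrinkling of smooth mappings and its applications. I*, Invent. Math. 130 (1997).

[EM09] Y. Eliashberg and N. Mishachev, *Wrinkled embeddings*, Contemp. Math. 498 (2009); arXiv:1108.1265.

[Ha06] J. I. Hall, *A characterization of the full wreath product*, J. Algebra 300 (2006).

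[HM90] A. Hatcher and D. McCullough, *Finite presentation of 3-manifold mapping class groups*, Lecture Notes in Math. 1425, Springer, 1990.

[HN12] E. Hatakenaka and T. Nosaka, *Some topological aspects of 4-fold symmetric quandle invariants of 3-manifolds*, Internat. J. Math. 23 (2012).

[IP02] M. Iori and R. Piergallini, *4-manifolds as covers of the 4-sphere branched over non-singular surfaces*, Geom. Topol. 6 (2002), 393–401.

[Mo85] J. M. Montesinos, *A note on moves and on irregular coverings of $S^4$*, Contemp. Math. 44 (1985).

[Mu25] A. Mukherjea, *Higher degree covering moves for 3-manifolds*, arXiv:2507.15141.

[Pi95] R. Piergallini, *Four-manifolds as 4-fold branched covers of $S^4$*, Topology 34 (1995), 497–508.

[PZ19] R. Piergallini and D. Zuddas, *On branched covering representation of 4-manifolds*, J. London Math. Soc. 100 (2019); arXiv:1602.07459.

[Th54] R. Thom, *Quelques propriétés globales des variétés différentiables*, Comment. Math. Helv. 28 (1954).

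[Wi09] N. Witte, *Constructing simplicial branched covers*, Adv. Geom. 9 (2009); arXiv:0707.1411.
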